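\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MT}{\mathrm{MTSO}(2)}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}

\title[Mapping class group actions and characteristic numbers]
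{Mapping class group actions, involutions, and characteristic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the mapping class group of a closed surface of genus $g$ acts smoothly and nontrivially on a compact connected manifold $M$ of dimension at most $g/24$. We show that $2^{\lceil g/8\rceil}$ divides the Euler characteristic of $M$, and all of its Pontryagin numbers if $M$ is closed and oriented. Nothing is assumed about invariant measures or about the action on homology. We also show that for $g\ge 400$ the smallest affine space on which this group acts nontrivially by polynomial automorphisms has dimension exactly $2g$, in every characteristic other than $2$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Mod(S_g)$ for the mapping class group of the closed oriented surface $S_g$ of genus $g$. For a compact smooth manifold $M$, possibly with boundary, $\Diff(M)$ denotes the group of its $C^\infty$ diffeomorphisms. For a field $\F$, the group of polynomial automorphisms of affine $n$-space is $\Aut(\A^n_\F)$.

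Chen--Lanier used finite subgroups to show that $\Mod(S_g)$ can act nontrivially on the sphere $\Sph^n$ only if $n$ is at least a constant times $g^{1/11}$. They conjectured that the true threshold is $2g-1$, the value given by the symplectic representation \cite{CL}. Behind their conjecture is the general question of the Zimmer program for these groups: on which manifolds of small dimension can $\Mod(S_g)$ act? Our main theorem gives an obstruction that applies to arbitrary compact manifolds, in a range of dimensions that is linear in $g$.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected smooth manifold of dimension $n\le g/24$, and suppose that there is a nontrivial homomorphism
\[
\Mod(S_g)\to\Diff(M).
\]
Then $\chi(M)$ is divisible by $2^{\lceil g/8\rceil}$. If $M$ is closed and oriented, then so is every Pontryagin number of $M$.
\end{theorem}

The signature is a combination of Pontryagin numbers with odd denominators, so we have the following special case.

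\begin{corollary}\label{cor:main}
Let $M$ be a compact connected smooth $n$-manifold. Suppose that $8\nmid\chi(M)$, or that $M$ is closed and oriented with signature not divisible by $8$. Then every homomorphism $\Mod(S_g)\to\Diff(M)$ with $g\ge 24n$ is trivial.
\end{corollary}

The range of dimensions is optimal up to the constant, because $\Mod(S_g)$ acts smoothly on the sphere $\Sph^{2g}$ of rays in $H_1(S_g;\R)\oplus\R$. Some condition on $M$ is needed in every dimension $n\ge2$. For example, the two-generator group $\Sp(2g,\F_2)$ is the deck group of a cover of $S_2$, and the Euler characteristic of this cover has $2$-adic valuation $g^2+1$.

For polynomial actions the same method gives the exact threshold.

\begin{theorem}\label{thm:poly}
Let $g\ge 400$ and let $\F$ be a field of characteristic other than $2$. There is a nontrivial homomorphism $\Mod(S_g)\to\Aut(\A^n_\F)$ if and only if $n\ge 2g$.
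\end{theorem}

We do not settle the conjecture of Chen--Lanier, which concerns homeomorphisms. Theorem~\ref{thm:poly} is its analogue for affine space. Theorem~\ref{thm:main} uses smoothness, and it gives no information when the numbers in question all vanish, as they do for closed manifolds of odd dimension.

As in \cite{CL}, the nontriviality of an action enters through a theorem of Lanier--Margalit.

\begin{theorem}[Lanier--Margalit, Theorem 1.1, \cite{LM}]\label{thm:LM}
Let $g\ge3$. The normal closure of a periodic element of $\Mod(S_g)$ is the whole group, unless the element is the identity or a hyperelliptic involution.
\end{theorem}

We now describe the method and compare our theorems with earlier work.

\p{Involutions and a virtual circle action}
The conjugacy classes of involutions in $\Mod(S_g)$ with fixed points form a sequence $\tau_u$, for $g/2\le u\le g$, where $g-u$ is the genus of the quotient. In the stable range, the classifying space of $\Mod(S_g)$ has the homology of an infinite loop space, and there the $\tau_u$ form an arithmetic progression. When we continue this progression to $u=0$ we reach $1-g$ copies of the half-turn of $\Sph^2$, which extends to a circle action. So a $K$-theory class has a value at $u=0$ that can be computed in two ways: by extrapolating from actual involutions, or from its rational Chern character. Both theorems come from comparing the answers.

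Periodic elements were used to detect stable cohomology by Glover--Mislin \cite{GM}. The idea of comparing cyclic actions on surfaces with circle actions, inside the infinite loop space, is due to Madsen--Tillmann \cite{MT} and Galatius--Madsen--Tillmann \cite{GMT}. Randal-Williams has recently computed $K$-theoretic characteristic classes of cyclic actions \cite{RW2}. Those papers study characteristic classes of surface bundles. We use the comparison to study actions on other spaces.

\p{Homomorphisms to diffeomorphism groups}
Morita showed that $\Diff^+(S_g)\to\Mod(S_g)$ has no section for large $g$ \cite{Morita}, and we take from him the idea of using Bott's vanishing theorem. His argument, like its extension to K3 surfaces \cite{GKT}, starts from a bundle whose characteristic classes are already known to be nonzero. For an arbitrary action there is no such information, and the involutions supply it. Taking $M=S_g$ in Theorem~\ref{thm:main} recovers Morita's theorem in large genus.

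Franks--Handel proved triviality of actions on surfaces of genus less than $2g$ for $g\ge7$, assuming smoothness in the case of $\Sph^2$ \cite{FH}. Finite subgroups also give a qualitative statement for each fixed compact manifold $M$. By Csik\'os--Pyber--Szab\'o \cite{CPS}, finite subgroups of $\Homeo(M)$ have nilpotent subgroups of bounded index, so the metacyclic groups of \cite{CL} exclude all but finitely many $g$. That bound depends on the homology of $M$. Ours depends only on the dimension and on the $2$-adic valuation of one characteristic number.

The closest statement we know to Corollary~\ref{cor:main} is Ye's theorem that $\SAut(F_r)$ acts trivially on connected orientable manifolds of dimension at most $r-2$ with $6\nmid\chi(M)$ \cite{Ye}. It relies on elementary abelian subgroups whose rank is linear in $r$. There are no such subgroups here: when $g$ is even, $\Mod(S_g)$ does not contain $(\Z/2)^3$. The recent work of Lee--Miller on the Zimmer program \cite{LeeMiller} assumes property~(T) and an invariant measure, and we use neither.

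\begin{question}
Does Theorem~\ref{thm:main} hold with an exponent that is quadratic in $g$? Does it hold for actions by homeomorphisms?
\end{question}

\p{Homomorphisms to polynomial automorphism groups}
Franks--Handel \cite{FH} and Korkmaz \cite{Korkmaz} showed that homomorphisms $\Mod(S_g)\to\GL(n,\C)$ are trivial for $n<2g$ and $g\ge3$. Theorem~\ref{thm:poly} removes the linearity hypothesis in large genus. Cantat--Xie showed that a complex variety with a \emph{faithful} action of $\Mod(S_g)$ by automorphisms has dimension at least $2g-1$ \cite{CX}. Since $\Mod(S_g)$ has many proper quotients, both finite and infinite, this does not bound the dimension of nontrivial actions. For homeomorphisms, Wang has constructed a faithful action on $\Sph^{2g-1}$ \cite{Wang}, which disproves a second conjecture from \cite{CL}.

\subsection*{Outline}
Section~\ref{sec:inv} establishes the extrapolation from involutions to the circle. Theorem~\ref{thm:main} is proved in Section~\ref{sec:diff} and Theorem~\ref{thm:poly} in Section~\ref{sec:poly}.

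\section{Involutions and the stable mapping class group}\label{sec:inv}

Throughout, $\Gamma=\Mod(S_g)$ and $k$ is an integer with
\begin{equation}\label{eq:k}
1\le k\le g/3-1 .
\end{equation}
The goal of this section is Proposition~\ref{prop:key}. We first construct the involutions and set up the $K$-theory. We then show in Lemma~\ref{lem:prog} that the involutions form a progression.

\p{The involutions}
Let $R$ be the $2$-sphere with its half-turn, and let $W=\Z/2\times\Sph^2$ be a pair of spheres that are exchanged. Given an oriented surface with an orientation-preserving involution, we \emph{add a pair of tubes} by removing an equivariantly embedded copy of $\Z/2\times(D^2\sqcup D^2)$ and gluing in $\Z/2\times(\Sph^1\times[0,1])$, respecting orientations.

Let $u$ be an integer with $g/2\le u\le g$. Start with $2u+1-g$ copies of $R$ and add $u$ pairs of tubes, using the first $2u-g$ pairs to make the surface connected. The result has Euler characteristic $2(2u+1-g)-4u=2-2g$, so it defines an involution $\tau_u\in\Gamma$. This involution has $2(2u+1-g)$ fixed points and its quotient has genus $g-u$. It is hyperelliptic only when $u=g$. By the classification of branched double covers, an orientation-preserving involution of $S_g$ is determined up to conjugacy by its number of fixed points.

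\p{Truncated $K$-theory}
Let $P_k$ be the Postnikov truncation of $BU$ that keeps the homotopy groups in degrees at most $2k$. It is an infinite loop space. For a connected complex $X$ we set $K_k(X)=[X,P_k]$. A virtual complex vector bundle on $X$ gives an element of $K_k(X)$ after we subtract its rank. The classes $c_i\in H^{2i}(X;\Z)$ and $\ch_i\in H^{2i}(X;\Q)$ are defined on $K_k(X)$ for $1\le i\le k$.

Obstruction theory gives two facts. First, $K_k(X)=\widetilde K(X)$ when $\dim X\le 2k$. Second, a map that is an isomorphism on integral homology in degrees at most $2k+1$ is an isomorphism on $K_k$.

Let $B=\RP^{2k}$, and let $L$ denote both the complex sign representation of $\Z/2$ and the associated line bundle on $B$. The group $\widetilde K(B)$ is cyclic of order $2^k$, generated by $L-1$, and $(L-1)^2=-2(L-1)$ \cite[Section 2.7]{Atiyah}. An involution $\tau\in\Gamma$ gives a map $B\to B\Z/2\to B\Gamma$. If $\xi\in K_k(B\Gamma)$ pulls back to $a(L-1)$ under this map, we call $a\in\Z/2^k$ the \emph{value of $\xi$ at $\tau$}. When the pullback is associated to a virtual representation of $\Z/2$, the value is the multiplicity of $L$, reduced modulo $2^k$.

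\p{The Madsen--Tillmann map}
Let $Z=\Omega^\infty\MT$ be the Madsen--Tillmann space, also written $\Omega^\infty\CP^\infty_{-1}$. By the Pontryagin--Thom construction, a smooth bundle $E\to X$ of closed oriented surfaces has a class $\alpha(E)$ in the abelian group $[X,Z]$. The fibers need not be connected. This class is natural in $X$ and additive under disjoint union. The components $Z_i$ of $Z$ are indexed by the integers, and a bundle with fiber $F$ maps to $Z_{\chi(F)/2}$. Since $B\Diff^+(S_g)\simeq B\Gamma$ by Earle--Eells \cite{EE}, we obtain a map $\alpha\colon B\Gamma\to Z_{1-g}$.

\begin{theorem}[Harer \cite{Harer}, Madsen--Weiss \cite{MW}; range from \cite{Boldsen,RW1}]\label{thm:MW}
The map $\alpha\colon B\Gamma\to Z_{1-g}$ is an isomorphism on $H_i(-;\Z)$ whenever $3i\le 2g-2$.
\end{theorem}

By \eqref{eq:k}, this range includes all $i\le 2k+1$. Since $\Gamma$ is perfect and $\pi_1(Z)$ is abelian, the theorem also shows that the components of $Z$ are simply connected.

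For a closed oriented surface $F$ with an orientation-preserving involution, let $[F]\in[B,Z]$ be the class of the bundle $\Sph^{2k}\times_{\Z/2}F\to B$. For every integer $u$ define
\[
s=2[R]-[W]\in[B,Z_0],\qquad f_u=(1-g)[R]+us\in[B,Z_{1-g}].
\]

\begin{lemma}\label{lem:prog}
For $g/2\le u\le g$, the class of $(S_g,\tau_u)$ is $f_u$.
\end{lemma}

\begin{proof}
The Pontryagin--Thom construction extends to cobordisms. It takes a bundle of closed oriented $1$-manifolds over $B$ to a point of the space $\mathcal Z=\mathrm{Map}(B,\Omega^{\infty-1}\MT)$, a bundle of cobordisms to a path in $\mathcal Z$, and gluing to concatenation. On bundles of closed surfaces it recovers $\alpha$, with values in $\pi_1(\mathcal Z)=[B,Z]$. See \cite[Section 2]{MT} and \cite{GMTW}.

Let $A$ and $A'$ be bundles of cobordisms from $\emptyset$ to $Y$, and let $C$ be one from $Y$ to $\emptyset$. Then $\alpha(A\cup C)-\alpha(A'\cup C)$ is represented by the path of $A$ followed by the reverse of the path of $A'$. So it does not depend on $C$.

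It follows that adding a pair of tubes changes $[F]$ by an amount that does not depend on $F$. Adding a pair of tubes to $W\sqcup W$ can produce $W$, so this amount is $-[W]$. The class of $(S_g,\tau_u)$ is therefore $(2u+1-g)[R]-u[W]=f_u$.
\end{proof}

For a function $a$ on the integers, write $\Delta_w a(u)=a(u+w)-a(u)$. Let $H$ be the Hopf bundle on $\CP^k$. It pulls back to $L$ under the standard map $B\subset\RP^{2k+1}\to\CP^k$.

\begin{proposition}\label{prop:key}
For each $\xi\in K_k(B\Gamma)$ there are a function $a\colon\Z\to\Z/2^k$ and a class $\eta\in\widetilde K(\CP^k)$ with the following properties.
\begin{enumerate}
\item For $g/2\le u\le g$, the value of $\xi$ at $\tau_u$ is $a(u)$.
\item The pullback of $\eta$ to $B$ is $a(0)(L-1)$. If $1\le i\le k$ and $\ch_i(\xi)=0$, then $\ch_i(\eta)=0$.
\item We have $\Delta_1^{k+1}a=0$, and $\Delta_2^{j}a=0$ whenever $3j>2k$.
\item If $k\ge2$ and the classes $c_1(\xi)$ and $c_2(\xi)$ are torsion, then $4$ divides $a(u)$ for every even $u$.
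\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:MW}, there is a unique $\zeta\in K_k(Z_{1-g})$ with $\alpha^*\zeta=\xi$. Define $a$ by $f_u^*\zeta=a(u)(L-1)$. Then (1) is Lemma~\ref{lem:prog}.

\medskip
The half-turn of $R$ extends to a circle action. So the sphere bundle defining $[R]$ is pulled back from the bundle $\Sph^{2k+1}\times_{\Sph^1}\Sph^2\to\CP^k$. Let $\eta$ be the pullback of $\zeta$ under $1-g$ times the class of this bundle. Then $\eta$ pulls back to $f_0^*\zeta$. Since $\alpha^*$ is injective on rational cohomology in degrees at most $2k$, the vanishing of $\ch_i(\xi)$ implies that of $\ch_i(\zeta)$ and of $\ch_i(\eta)$. This proves (2).

\medskip
For (3), let $w\in\{1,2\}$. The class $ws$ is null on $\RP^w$. For $w=1$ this is because $Z_0$ is simply connected. For $w=2$ it is because $[\RP^2,Z_0]\cong\pi_2(Z_0)/2$ is killed by $2$. So $ws$ factors through a pointed map $\sigma\colon C\to Z_0$, where $C=B/\RP^w$.

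Fix $u$, and let $\theta\in K_k(B\times C^j)$ be the pullback of $\zeta$ under the map
\[
(b,x_1,\dots,x_j)\mapsto f_u(b)+\sigma(x_1)+\dots+\sigma(x_j).
\]
Let $e_i$ be the self-map of $B\times C^j$ that replaces $x_i$ by the basepoint, and put $\theta'=\prod_i(1-e_i^*)\theta$. Expanding the product shows that $\theta'$ pulls back along the diagonal $B\to B\times C^j$ to $\Delta_w^ja(u)\,(L-1)$.

By the stable splitting of a product, $\theta'$ comes from the smash product $B_+\wedge C^{\wedge j}$. Apart from the basepoint, the cells of this space have dimension at least $(w+1)j$. If $(w+1)j>2k$, every map from $B$ to it is null, and so $\Delta_w^ja(u)=0$. This proves (3).

\medskip
For (4), the classes $c_1(\zeta)$ and $c_2(\zeta)$ are torsion by Theorem~\ref{thm:MW}. As $Z_{1-g}$ is simply connected, $c_1(\zeta)=0$. The class $c_2(\zeta)$ is the Bockstein of a class in $H^3(Z_{1-g};\Q/\Z)$. Simple connectivity also gives
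\[
H_3(Z_{1-g}\times Z_0)=H_3(Z_{1-g})\oplus H_3(Z_0).
\]
So the addition map $Z_{1-g}\times Z_0\to Z_{1-g}$ pulls $c_2(\zeta)$ back to $c_2(\zeta)\times1+1\times c'$ for some class $c'$. Hence
\[
f_u^*c_2(\zeta)=f_0^*c_2(\zeta)+u\,s^*c'\quad\text{in } H^4(B;\Z)=\Z/2 .
\]
The first term is zero, since $f_0$ factors through $\CP^k$, whose cohomology has no torsion. For even $u$, then, both $c_1$ and $c_2$ of $a(u)(L-1)$ vanish. The total Chern class is $(1+t)^{a(u)}$, where $t$ and $t^2$ generate $H^2(B;\Z)$ and $H^4(B;\Z)$. So $a(u)$ and $\binom{a(u)}2$ are even, which means that $4$ divides $a(u)$.
\end{proof}

\section{Homomorphisms to diffeomorphism groups}\label{sec:diff}

The proof of Theorem~\ref{thm:main} rests on two lemmas. Lemma~\ref{lem:class} produces a class whose values at involutions record a characteristic number, and whose Chern character vanishes in high degrees. Lemma~\ref{lem:log} shows that for such a class $a(0)$ is highly divisible by $2$.

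We use Bott's vanishing theorem \cite{Bott}: for a smooth foliation of codimension $n$, every polynomial in the rational Pontryagin classes of the normal bundle vanishes in degrees greater than $2n$.

\begin{lemma}\label{lem:class}
Let $\Gamma$ act smoothly on a compact connected manifold $M$ of dimension $n\ge1$. Let $c$ be $\chi(M)$ or, if $M$ is closed and oriented, a Pontryagin number of $M$. There is a class $\xi\in K_k(B\Gamma)$ such that
\begin{enumerate}
\item $\ch_i(\xi)=0$ for $n<i\le k$, and
\item $\xi$ has value $2^{n-1}c$ at every involution that acts nontrivially on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $B\Gamma$ has a model with finite skeleta. Let $X$ be the $(2k+2)$-skeleton, so that $K_k(X)=K_k(B\Gamma)$. Let $\pi\colon E\to X$ be the flat $M$-bundle given by the action, and let $T$ be its vertical tangent bundle. Up to homotopy we may replace $X$ by an open manifold and $M$ by its interior. Then $T$ is the normal bundle of the horizontal foliation. By Bott's theorem, the rational Pontryagin ring of $T$ vanishes in degrees greater than $2n$.

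We will construct $\xi\in K^0(X)$ of rank $2^nc$ that satisfies (1). For each involution $\tau$ acting nontrivially, its pullback to $B$ will be associated to a virtual representation of $\langle\tau\rangle$ in which $\tau$ has trace $0$. Such a representation equals $2^{n-1}c\,(1+L)$, which gives (2). Since $M$ is connected, every component of the fixed set of $\tau$ has positive codimension.

\medskip
Suppose first that $c=\chi(M)$. Let $V=\bigoplus_{i=0}^n\Lambda^i(T\otimes\C)$, and let $\xi$ be the image of $V$ under the Becker--Gottlieb transfer $K^0(E)\to K^0(X)$ \cite{BG}. Its rank is $2^n\chi(M)$. The transfer is induced by a stable map, so it commutes with $\ch_i$. The class $\ch_i(V)$ lies in degree $2i$ of the Pontryagin ring of $T$, and (1) follows.

Choose a $\tau$-equivariant triangulation of $M$ in which each invariant simplex is fixed pointwise. By additivity of the transfer \cite[Section IV.2]{LMS}, the pullback of $\xi$ to $B$ is associated to the virtual representation
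\[
\sum_{\sigma}(-1)^{\dim\sigma}\,\mathrm{Ind}_{\mathrm{Stab}(\sigma)}^{\langle\tau\rangle}V_\sigma .
\]
Here $\sigma$ runs over the orbits of simplices and $V_\sigma$ is the fiber at a barycenter. A free orbit contributes $0$ to the trace of $\tau$. At a fixed point $x$, the trace of $\tau$ on $V_x$ is $\det(1+D_x\tau)$. This is also $0$, since $D_x\tau$ has $-1$ as an eigenvalue.

\medskip
Now suppose that $c$ is a Pontryagin number, so that $n=4q$. The action preserves orientation because $\Gamma$ is perfect. Let $\pm x_1,\dots,\pm x_{2q}$ be the Chern roots of $T\otimes\C$. Then $c=\langle S(x_1^2,\dots,x_{2q}^2),[M]\rangle$, where $S$ is a homogeneous symmetric polynomial of degree $q$ with integer coefficients. Substituting $e^{x_j}+e^{-x_j}-2$ for the $j$th variable of $S$ gives the Chern character of a virtual bundle $U$, which is an integer polynomial in the exterior powers of $T\otimes\C$. We have $\ch(U)=S(x_1^2,\dots,x_{2q}^2)$ up to terms of degree greater than $n$.

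Let $V=\psi^2U$, where $\psi^2$ is the Adams operation. Let $\xi$ be the index of the fiberwise signature operator with coefficients in $V$. The index theorem for families \cite{AS4} gives
\[
\ch(\xi)=\pi_*\Big(\ch(V)\prod_{j=1}^{2q}\frac{x_j}{\tanh(x_j/2)}\Big).
\]
The integrand lies in the Pontryagin ring of $T$, which proves (1). Its lowest term is $2^{2q}S(x_1^2,\dots,x_{2q}^2)\cdot2^{2q}$, so $\xi$ has rank $2^nc$.

The pullback of $\xi$ to $B$ is associated to the $\langle\tau\rangle$-equivariant index on $M$. By the Lefschetz formula \cite{AS3}, the trace of $\tau$ on this index is a sum of integrals over the components $F$ of the fixed set. Each integrand is a multiple of $\ch(V^+)-\ch(V^-)$, where $V|_F=V^++V^-\otimes L$ is the decomposition into eigenbundles. Since $\psi^2L=1$, we have $V^-=0$. The remaining class $\ch(V^+)$ is the restriction of $\ch(V)$, which has no terms of degree less than $n$. It vanishes because $\dim F<n$. So the trace is $0$.
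\end{proof}

Let $v$ denote the $2$-adic valuation, and put $m=k+1$. Every class in $\widetilde K(\CP^k)$ can be written as $\eta=\sum_{r=1}^k\gamma_r(H-1)^r$ with $\gamma_r\in\Z$. Its pullback to $B$ is $A(\eta)(L-1)$, where
\[
A(\eta)=\sum_{r=1}^k\gamma_r(-2)^{r-1}.
\]

\begin{lemma}\label{lem:log}
Suppose that $1\le n\le m/2$ and that $\ch_i(\eta)=0$ for $n<i\le k$. Then
\[
v(A(\eta))\ \ge\ m-n\log_2(2m/n).
\]
\end{lemma}

\begin{proof}
Let $x=c_1(H)$. We have $\ch(\eta)=\sum_{i=1}^n b_ix^i/i!$, and the $b_i$ are integers because $\ch(\eta)$ is an integer combination of powers of $e^x$. Substituting $x=\log(1+y)$ shows that $\gamma_1,\dots,\gamma_k$ are the first coefficients of the series
\[
\sum_{i=1}^n\frac{b_i}{i!}\,\big(\log(1+y)\big)^i=\sum_{r\ge1}\gamma_ry^r .
\]
We use this formula to define $\gamma_r\in\Q$ for $r>k$.

In $\Q_2$, the series for $\log(1+y)$ converges at $y=-2$, and its sum is $\log(-1)=0$. Therefore $\sum_{r\ge1}\gamma_r(-2)^r=0$, that is,
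\[
A(\eta)=-\sum_{r\ge m}\gamma_r(-2)^{r-1}.
\]

The coefficient of $y^r$ in $(\log(1+y))^i$ is a sum of terms $\pm1/(r_1\cdots r_i)$ with $r_1+\dots+r_i=r$. We have
\[
v(r_1\cdots r_i)\le\log_2(r_1\cdots r_i)\le i\log_2(r/i),
\]
and $v(i!)\le i-1$. Hence
\[
v\big(\gamma_r(-2)^{r-1}\big)\ge\min_{1\le i\le n}\big(r-i\log_2(2r/i)\big).
\]
In the region $r\ge 2i$, the function $r-i\log_2(2r/i)$ increases with $r$ and decreases with $i$. So for $r\ge m$ and $i\le n$ it is at least its value at $r=m$ and $i=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The action is nontrivial, so $n\ge1$ and $g\ge24$. Take $m=\lfloor g/3\rfloor$ and $k=m-1$. Then $8n\le m$. Let $c$ be one of the numbers in the statement. Take $\xi$ from Lemma~\ref{lem:class}, and take $a$ and $\eta$ from Proposition~\ref{prop:key}.

By Theorem~\ref{thm:LM}, the involution $\tau_u$ acts nontrivially on $M$ for $g/2\le u<g$. So $a(u)=2^{n-1}c$ for $\lfloor g/2\rfloor\ge k+1$ consecutive values of $u$. A solution of $\Delta_1^{k+1}a=0$ is determined by any $k+1$ consecutive values, and so $a$ is constant. In particular
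\[
2^{n-1}c\equiv a(0)\equiv A(\eta)\pmod{2^{m-1}}.
\]
Lemma~\ref{lem:log} applies to $\eta$, and the bound it gives is at most $m-1$. We conclude that
\[
v(c)\ \ge\ m+1-n\log_2(4m/n).
\]
The function $n\log_2(4m/n)$ increases with $n$ for $n\le m/8$, so it is at most $5m/8$. Thus $v(c)\ge1+3m/8>g/8$.
\end{proof}

\section{Homomorphisms to polynomial automorphism groups}\label{sec:poly}

For Theorem~\ref{thm:poly} we use a class whose Chern classes are all torsion, and whose values at involutions are represented by small integers. The next lemma shows that the congruences of Proposition~\ref{prop:key} then become equalities.

In this section $g\ge400$, and we set
\[
\ell=\lceil\log_2 2g\rceil,\qquad k=3\ell+1,\qquad N=\lfloor g/2\rfloor-\lceil g/4\rceil .
\]
Since $\ell<\log_2g+2$, we have $N\ge g/4-2\ge8\ell$, and \eqref{eq:k} holds.

\begin{lemma}\label{lem:linear}
Let $\xi\in K_k(B\Gamma)$ have torsion Chern classes. Suppose that for each even $u$ with $g/2\le u\le g$, the value of $\xi$ at $\tau_u$ is represented by an integer $d(u)$ with $0\le d(u)<2g$. Then there is an integer $p\ge0$ such that $d(u)=2pu$ for all of these $u$.
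\end{lemma}

\begin{proof}
Take $a$ and $\eta$ from Proposition~\ref{prop:key}. The Chern character is injective on $\widetilde K(\CP^k)$, so $\eta=0$ and $a(0)=0$. By part (4) of the proposition, $D(t)=d(2t)/4$ is an integer in $[0,g/2)$. It is defined for the $N+1$ integers $t$ with $g/4\le t\le g/2$.

We first show that $D$ is a polynomial. Let $j=2\ell+1$, so that $3j>2k$. By part (3), the $j$th differences of the function $4D$ are divisible by $2^k$. Their absolute values are less than $2^{j-1}\cdot 2g\le2^{3\ell}<2^k$, so they vanish. Hence $D$ is a polynomial of some degree $e\le2\ell$.

Next we show that $e\le1$. Suppose that $e\ge2$, and let $w=\lfloor N/e\rfloor$. As $N/e\ge4$, we have $w\ge4$ and $w\ge4N/(5e)$. The constant $\Delta_1^eD$ is a nonzero integer, and $\Delta_w^eD=w^e\Delta_1^eD$. We can compute $\Delta_w^eD$ from values of $D$ in the given interval, so $w^e<2^{e-1}\cdot g/2$. Therefore
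\[
\frac g4>\Big(\frac w2\Big)^{e}\ge\Big(\frac{2N}{5e}\Big)^2\,2^{e-2}
=\frac{N^2}{25}\cdot\frac{2^e}{e^2}\ge\frac{8N^2}{225}.
\]
This is false, since $N\ge g/4-2$ and $g\ge400$.

So $D(t)=pt+b$ with $p,b\in\Z$. We have $|p|<g/(2N)$ and $\lceil g/4\rceil\le2N$, which gives $|b|<3g/2$. The functions $t\mapsto a(2t)$ and $t\mapsto4(pt+b)$ from $\Z$ to $\Z/2^k$ both have vanishing $j$th differences. They agree at $N+1\ge j$ consecutive integers, so they agree everywhere. At $t=0$ this says that $2^k$ divides $4b$. Since $|4b|<6g<2^k$, we get $b=0$. Thus $d(u)=2pu$, and $p\ge0$ because $d(u)\ge0$.
\end{proof}

We need two more facts. The first is Smith theory in \'etale cohomology: in characteristic other than $2$, the fixed locus of an involution of $\A^n$ is acyclic modulo $2$, and in particular geometrically connected \cite[Section 7]{SerreFinite}. The second is Brauer lifting: for a representation of a finite group over $\F_q$, there is a virtual complex character that agrees with its Brauer character on all elements of order prime to $q$ \cite[Section 18.4]{SerreRep}. The passage to a finite field below follows Bass--Lubotzky \cite{BL}.

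\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For $n\ge2g$, the action on $H_1(S_g;\F)\oplus\F^{n-2g}$ is nontrivial. Suppose for a contradiction that $n<2g$ and that $\Gamma$ acts nontrivially on $\A^n_\F$.

Since $\Gamma$ is finitely generated, the action is defined over a finitely generated subring of $\F$ containing $1/2$. Choose $\gamma\in\Gamma$ acting nontrivially, a nonzero coefficient of the polynomial map $\gamma-\mathrm{id}$, and a maximal ideal that avoids this coefficient. Reducing modulo the ideal, we may assume that $\F=\F_q$ with $q$ odd.

The fixed locus of $\tau_u$ is smooth, and its tangent space at a point $x$ is the fixed space of $D_x\tau_u$. Since the locus is geometrically connected, the multiplicity $d(u)$ of the eigenvalue $-1$ of $D_x\tau_u$ does not depend on $x$. We have $0\le d(u)\le n<2g$. By Theorem~\ref{thm:LM}, $d(u)>0$ when $u<g$.

\medskip
We now construct a class with values $d(u)$. The group $\Gamma$ acts on the finite set $\F_q^n$, and by derivatives on the finite vector space $\bigoplus_{x\in\F_q^n}T_x\A^n$. Both actions factor through one finite quotient of $\Gamma$. Let $\rho$ be the permutation character of the first, and let $\beta$ be a Brauer lift of the second. Then
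\[
\beta(1)=n\,\rho(1),\qquad\beta(\tau_u)=(n-2d(u))\,\rho(\tau_u).
\]
The number $\rho(1)=q^n$ is odd, and so the number $\rho(\tau_u)$ of fixed points is odd as well.

Let $\xi=\beta\rho^{2^k-1}$. The $2^k$th power of an odd number is $1$ modulo $2^{k+1}$. So the multiplicity of $L$ in the restriction of $\xi$ to $\langle\tau_u\rangle$ is
\[
\tfrac12\big(\xi(1)-\xi(\tau_u)\big)\equiv d(u)\pmod{2^k}.
\]
The Chern classes of $\xi$ are torsion, since they come from a finite group. Lemma~\ref{lem:linear} now gives $d(u)=2pu$ for even $u$, and $p\ge1$ because $d$ is not identically zero on even $u$.

\medskip
Finally we use a non-cyclic subgroup. Choose positive integers $b_1,b_2,b_3$ that are congruent to $1-g$ modulo $4$ and have sum $g+3$. This is possible because $3(1-g)\equiv g+3 \pmod 4$. Let $\sigma_1,\sigma_2,\sigma_3$ be the involutions in $G=(\Z/2)^2$. The $b_i$ have the same parity, so there is a connected $G$-cover of $\Sph^2$ with $b_i$ branch points of monodromy $\sigma_i$. Its Euler characteristic is $8-2(g+3)=2-2g$, and so it embeds $G$ in $\Gamma$.

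The involution $\sigma_i$ has $2b_i$ fixed points, so it is conjugate to $\tau_{u_i}$ with $u_i=(g-1+b_i)/2$. Each $u_i$ is even, and $u_1+u_2+u_3=2g$.

As $q^n$ is odd, $G$ fixes a point of $\F_q^n$. The tangent space there is a sum of $n$ characters of $G$, and each character takes the value $-1$ on at most two of the $\sigma_i$. Therefore
\[
2n\ \ge\ d(u_1)+d(u_2)+d(u_3)\ =\ 4pg\ \ge\ 4g ,
\]
which contradicts $n<2g$.
\end{proof}

\end{document}
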